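\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{mainThm}{Theorem}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Eg}[subsubsection]{Example}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ghat}{\widehat{\Gamma}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Res}{\operatorname{Res}}
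\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}

\title[Theta torsors and congruence kernels]{Theta torsors in characteristic $p$ and free subgroups of congruence kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 2$. We show that the congruence kernel of an arithmetic lattice contains a free pro-$p$ group of infinite rank in two cases: for all lattices of the simplest type in $\mathrm{SU}(n,1)$ and all primes $p$, and for the lattices in $\mathrm{Sp}(n,1)$ whose quaternion algebra comes from a supersingular elliptic curve in characteristic $p$. It follows that every finite nilpotent group acts freely on a closed complex hyperbolic manifold and on a closed quaternionic hyperbolic manifold of each dimension $n$. The finite quotients are obtained from a universal unipotent torsor on an abelian variety over $\overline{\mathbb{F}}_p$. The first layer of this torsor also gives an analog of the Eisenstein measure, with values in completed cohomology.
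\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
An arithmetic group $\Gamma$ has a profinite completion $\Ghat$ and a congruence completion $\overline{\Gamma}$. They are related by an exact sequence
\[ 1\to C\to \Ghat\to\overline{\Gamma}\to 1, \]
and the congruence subgroup problem asks for the structure of $C$. For simply connected simple groups, Serre conjectured that $C$ is finite in higher rank and infinite in rank one, see \cite{Serre, PrasadRapinchuk}. In the rank one cases that are best understood, $C$ is also very far from abelian. It is free profinite for $\mathrm{SL}_2(\ZZ)$ by Mel'nikov \cite{Melnikov}, and it contains non-abelian free profinite groups for Bianchi groups and standard lattices in $\mathrm{SO}(n,1)$ by Lubotzky \cite{Lubotzky82, Lubotzky96}. The source of these subgroups is a surjection from a finite index subgroup of $\Gamma$ onto a free group.

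In this paper we construct free pro-$p$ subgroups of $C$ for complex and quaternionic hyperbolic lattices of every dimension. In the quaternionic case free quotients cannot be used: by property (T), no finite index subgroup maps onto $\ZZ$. We use geometry in characteristic $p$ instead. The lattice acts on an abelian variety over $\overline{\FF}_p$ and preserves a line bundle whose positive powers have cohomology only in degree one. This produces an equivariant torsor under a large unipotent group, and the fibers of the torsor give our finite quotients.

Our starting point is the work of Graham, van Hoften and Howe \cite{GvHH}. Following Katz, they obtain an Eisenstein measure by restricting the rational function $(1-m^2[m]^*)\wp$ to the torsion of an elliptic curve, and their construction makes no distinction between ordinary and supersingular curves. The first layer of our torsor is described in the same way, by restricting rational sections $(\gamma-1)s$ of a line bundle to torsion subschemes, where $\gamma\in\Gamma$. In the quaternionic case the abelian variety is supersingular, and the resulting classes have no counterpart in rational cohomology.

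\subsection{Free subgroups of congruence kernels}\label{Sub:IntroMain}
Let $F$ be a totally real field. Let $D$ be either a totally imaginary quadratic extension of $F$ (the \emph{complex case}) or a totally definite quaternion algebra over $F$ (the \emph{quaternionic case}), with its standard involution. Fix $n\geq 2$ and a hermitian form $h$ on $V=D^{n+1}$ which has signature $(n,1)$ at one real place and is positive definite at the others. Put $G=\Res_{F/\QQ}\SU(V,h)$ and let $\Gamma\subset G(\QQ)$ be an arithmetic subgroup. Up to commensurability, these groups are the lattices of the simplest type in $\SU(n,1)$ and all of the lattices in $\Sp(n,1)$.

Write $D_{p,\infty}$ for the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$, and set
\[ \Sigma(D)=\begin{cases} \{\text{all primes}\} & \text{in the complex case,}\\
\{p : D\simeq D_{p,\infty}\otimes_\QQ F\} & \text{in the quaternionic case.}\end{cases} \]
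In the second case, $p\in\Sigma(D)$ if and only if the finite places at which $D$ ramifies are exactly the places above $p$ of odd local degree. Let $C^\circ\subset C$ be the closure of the commutator subgroup $[C,\Ghat]$.

\begin{mainThm}\label{Thm:Free}
Let $p\in\Sigma(D)$ and $r\geq 1$. For Haar-almost every $(c_1,\dots,c_r)\in (C^\circ)^r$, the images of the $c_i$ in the maximal pro-$p$ quotient of $C^\circ$ are a basis of a free pro-$p$ subgroup. In particular, $C$ contains a free pro-$p$ group of countably infinite rank.
\end{mainThm}

Thus $C$ is infinite, as Serre's conjecture predicts, but the theorem says much more: no open subgroup of $C$ satisfies a law, and every countably based pro-$p$ group is a quotient of a closed subgroup of $C$. For finite quotients we deduce the following.

\begin{mainThm}\label{Thm:Nilpotent}
Let $P$ be a finite nilpotent group.
\begin{enumerate}
\item If every prime dividing $|P|$ lies in $\Sigma(D)$, then there are a torsion-free finite index subgroup $\Gamma_1\subset\Gamma$ and a homomorphism $\Gamma_1\to P$ which is surjective on the intersection of $\Gamma_1$ with every congruence subgroup.
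\item For every $n\geq2$, the group $P$ acts freely by isometries on a closed complex hyperbolic manifold of complex dimension $n$, and on a closed quaternionic hyperbolic manifold of quaternionic dimension $n$.
\end{enumerate}
\end{mainThm}

\begin{Eg}
For the group of matrices in $\Sp(n,1)$ with entries in the Hurwitz order, we have $\Sigma(D)=\{2\}$. Every finite $2$-group is therefore a quotient of a finite index subgroup. If $F=\QQ(\sqrt5)$ and $D$ is unramified at all finite places, then $\Sigma(D)$ consists of $5$ and the primes $p\equiv\pm2 \bmod 5$. This is the algebra that gives the cocompact lattice of smallest covolume in $\Sp(n,1)$, see \cite{EmeryKim}.
\end{Eg}

\subsubsection{} We compare these statements with earlier work and point out their limits.

\begin{Rem}
In the complex case, $C$ is infinite because some finite index subgroup has positive first Betti number. This goes back to Kazhdan \cite{Kazhdan}, who used theta series. Belolipetsky and Lubotzky \cite[\S5]{BelolipetskyLubotzky} raised the problem of making a given finite group act on a closed complex hyperbolic manifold of a given dimension $n>2$. Theorem \ref{Thm:Nilpotent} solves it for nilpotent groups. For $n=2$ there are lattices with free quotients and all finite groups occur, see \cite{BelolipetskyLubotzky, LubotzkyStover}. For a recent discussion of the congruence subgroup problem in $\Sp(n,1)$, see \cite{LinearProfinite}.
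\end{Rem}

\begin{Rem}
The set $\Sigma(D)$ can be empty, for example when $D$ ramifies at places of two different residue characteristics. We prove nothing about those lattices. We also give no upper bound for $C$.
\end{Rem}

\subsection{Line bundles of index one}
Let $k=\overline{\FF}_p$. An \emph{index one datum} $(B,\lambda,\Gamma)$ consists of an abelian variety $B/k$, a symmetric isogeny $\lambda:B\to B^\vee$ whose associated line bundle $L$ has its cohomology in degree one, and a finitely generated group $\Gamma$ of automorphisms of $(B,\lambda)$. Roughly speaking, the datum is \emph{framed} if $B$ is isogenous to a product of abelian subvarieties, each fixed pointwise by an infinite arithmetic subgroup of $\Gamma$. See \S\ref{Sub:Data} for the precise definitions, including that of $C^\circ$ in this setting. Theorem \ref{Thm:Free} is deduced from the following result.

\begin{mainThm}\label{Thm:General}
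Let $(B,\lambda,\Gamma)$ be a framed index one datum over $k$, and let $r\geq1$. Then almost every element of $(C^\circ)^r$ maps to a basis of a free pro-$p$ subgroup of the maximal pro-$p$ quotient of $C^\circ$.
\end{mainThm}

\subsection{Sketch of proof}
A class $\xi\in H^1(B,L)$ defines a bundle of affine lines on $B$. It has no automorphisms, so the stabilizer of $\xi$ acts on it. If $C$ acted trivially on the fibers, then most fibers over $B[\ell]$ would have a distinguished point. We show that these points vary algebraically along each factor of $B$, and a Hartogs-type argument assembles them into a global section. This forces $\xi=0$. In this way we obtain many characters of $C^\circ$.

The non-abelian structure comes from the vanishing of $H^2(B,L^a)$ for all $a\geq1$. Iterated extensions of the $L^a$ are unobstructed, so they are classified by a free associative algebra $\Lambda$. The group $\Gamma$ acts on $\Lambda$, and semilinearly on the universal extension. Each fiber of the universal extension is then a unipotent representation of $C^\circ$, on which an open subgroup acts by left multiplications in $\Lambda$. The characters from the first step show that the leading terms of these multiplications satisfy no multilinear identity. A polarization argument converts this into the freeness of random elements.

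\begin{Rem}
Several ingredients have precedents. Kings and Sprang \cite{KingsSprang} obtain Eisenstein classes for arithmetic groups from the equivariant coherent cohomology of the Poincar\'e bundle. Polishchuk \cite{Polishchuk} relates Massey products on elliptic curves to indefinite theta series, which suggested our terminology. Proposition \ref{Prop:Universal} is an unobstructed case of non-commutative deformation theory in the style of Laudal \cite{Laudal}. Excluding one relation at a time on a set of measure zero is a standard way to find abstract free subgroups, see e.g.\ \cite{Abert}.
\end{Rem}

\subsection{The theta measure}
The proof above uses only torsion points of order prime to $p$. One can also restrict to the $p$-divisible group of $B$, whose functions are the measures on $T_pB^\vee$ by the integral Fourier transform of \cite[\S7]{GvHH}. For $\Gamma'\subset\Gamma$ of finite index, write
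\[ \widetilde H^1(\Gamma',k)=\varinjlim_j H^1(\Gamma'\cap\Gamma(p^j),k) \]
for the completed cohomology in degree one.

\begin{mainThm}\label{Thm:Measure}
In the quaternionic case, let $p\in\Sigma(D)$. There are a finite index subgroup $\Gamma'\subset\Gamma$ and a supersingular abelian variety $B$ with an action of $\Gamma$ such that the theta measure of \S\ref{Sub:MeasureConstruction},
\[ \cO(T_pB^\vee)\to\widetilde H^1(\Gamma',k), \]
has infinite dimensional image.
\end{mainThm}

\subsection{Leitfaden}
In \S\ref{Sec:IndexOne} we introduce index one data and compute the action of congruence subgroups on the line bundle and its cohomology. In \S\ref{Sec:Theta} we define the theta characters and prove that they do not vanish. The universal torsor is constructed in \S\ref{Sec:Universal}, and Theorem \ref{Thm:General} is proved in \S\ref{Sec:Free}. We apply it to lattices in \S\ref{Sec:Lattices}. The theta measure is treated in \S\ref{Sec:Measure}, which does not use \S\ref{Sec:Universal} or \S\ref{Sec:Free}.

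\section{Index one data}\label{Sec:IndexOne}
In \S\ref{Sub:Data} we fix our setting. In \S\ref{Sub:Character} we describe the action of congruence subgroups over torsion subschemes, and in \S\ref{Sub:Scalars} we deduce that $C^\circ$ acts trivially on coherent cohomology. Throughout, $k=\overline{\FF}_p$, and $\mathcal V_x$ denotes the fiber of a vector bundle $\mathcal V$ at a point $x$.

\subsection{Preliminaries}\label{Sub:Data}
Let $B/k$ be an abelian variety of dimension $g$, and let $\cP$ be the rigidified Poincar\'e bundle on $B\times B^\vee$. A line bundle $M$ is \emph{non-degenerate} if $\phi_M:B\to B^\vee$ is an isogeny. We use the following facts from \cite[\S16]{Mumford}. One has $\chi(M)^2=\deg\phi_M$. If $M$ is non-degenerate, then $H^i(B,M)\neq0$ for exactly one $i$, called the \emph{index} of $M$. For $H$ ample, the index is the number of positive roots, counted with multiplicity, of the polynomial $t\mapsto\chi(H^t\otimes M)$. In particular, the index is unchanged by taking positive powers and by pulling back along isogenies.

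\begin{Def}\label{Def:Datum}
An \emph{index one datum} is a triple $(B,\lambda,\Gamma)$, where $\lambda:B\to B^\vee$ is a symmetric isogeny such that $L=(1,\lambda)^*\cP$ has index one, and where $\Gamma$ is a finitely generated subgroup of $\{\gamma\in\End(B)^\times:\gamma^\vee\lambda\gamma=\lambda\}$.
\end{Def}

We fix such a datum until the end of \S\ref{Sec:Free}. We have $\phi_L=2\lambda$ and
\begin{equation}\label{Eq:Vanishing}
H^0(B,L^a)=H^2(B,L^a)=0,\qquad H^1(B,L^a)\neq0\qquad\text{for all }a\geq1.
\end{equation}
Let $\gamma\in\Gamma$ act on $B^\vee$ by $(\gamma^\vee)^{-1}$, so that $\lambda$ is equivariant. The bundle $\cP$ has a unique $\Gamma$-linearization which is trivial on the fiber at the origin. This makes each $L^a$ equivariant.

\subsubsection{}
Let $\Gamma(N)=\Gamma\cap(1+N\End(B))$, which is the kernel of the action on the group scheme $B[N]$. We define
\[ C=\ker\big(\Ghat\to(\End(B)\otimes\widehat\ZZ)^\times\big),\qquad C^\circ=\overline{[C,\Ghat]}. \]
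For $\Gamma'\subset\Gamma$ of finite index, we identify $\Ghat'$ with its closure in $\Ghat$. Finitely generated subgroups of $\mathrm{GL}_m(k)$ are finite. Hence every finite dimensional $k$-representation of $\Gamma'$ extends uniquely to a continuous representation of $\Ghat'$ with finite image. We use these extensions without further comment.

\subsubsection{}
For $u\in\End^0(B)$ put $u^\dagger=\lambda^{-1}u^\vee\lambda$, and let $\mathbf U(B,\lambda)$ be the algebraic group over $\QQ$ defined by $u^\dagger u=1$.

\begin{Def}\label{Def:Frame}
A \emph{frame} is a collection of non-zero abelian subvarieties $A_i\subset B$ and algebraic subgroups $G_i\subset\mathbf U(B,\lambda)$, for $0\leq i\leq n$, such that:
\begin{itemize}
\item The sum map $\pi:A_0\times\dots\times A_n\to B$ is an isogeny.
\item Each $G_i$ is simply connected and almost $\QQ$-simple, and $G_i(\RR)$ is not compact.
\item The group $\Gamma$ contains an arithmetic subgroup $\Gamma_i$ of $G_i(\QQ)$ acting trivially on $A_i$.
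\end{itemize}
The datum is \emph{framed} if it admits a frame.
\end{Def}

\subsection{The universal character}\label{Sub:Character}
Let $N\geq1$. The restriction of $(N\times1)^*\cP\simeq(1\times N)^*\cP$ to $B\times B^\vee[N]$ has a unique trivialization $\tau$ extending the rigidification along $0\times B^\vee[N]$. On scheme-valued points we write $\tau(y,x')\in\cP_{(Ny,x')}$. The formula
\[ \tau(y+t,x')=\kappa_N(t,x')\,\tau(y,x'),\qquad t\in B[N], \]
defines the Weil pairing $\kappa_N:B[N]\times B^\vee[N]\to\mu_N$, up to a choice of sign. It is the universal character of Cartier duality. We recall from \cite[\S\S15, 20, 23]{Mumford} that $\kappa_N$ is perfect, that $u^\vee$ is adjoint to $u$, that $(x,y)\mapsto\kappa_N(x,\lambda y)$ is skew-symmetric, and that
\begin{equation}\label{Eq:Compatibility}
\kappa_{NN'}(x,x')=\kappa_N(N'x,x')\qquad\text{for }x\in B[NN'],\ x'\in B^\vee[N].
\end{equation}

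\begin{Lem}\label{Lem:Multiplier}
An element $\gamma=1+NX$ of $\Gamma(N)$ acts on $L|_{B[N]}$ as multiplication by the function $x\mapsto\kappa_N(Xx,\lambda x)$. In particular, $\Gamma(N^2)$ acts trivially on $L|_{B[N]}$.
\end{Lem}
\begin{proof}
The uniqueness of $\tau$ gives $\gamma\cdot\tau(y,x')=\tau(\gamma y,\gamma x')$. Let $x$ be a scheme-valued point of $B[N]$. Locally for the fppf topology we may write $x=Ny$, and then $\tau(y,\lambda x)$ generates $L_x$. Since $\gamma y=y+Xx$ and $\gamma(\lambda x)=\lambda x$, we find
\[ \gamma\cdot\tau(y,\lambda x)=\tau(y+Xx,\lambda x)=\kappa_N(Xx,\lambda x)\,\tau(y,\lambda x). \qedhere \]
\end{proof}

Every $x\in B(k)$ is torsion. It follows that $C$ fixes $x$ and acts trivially on $L_x$.

\subsection{The action on cohomology}\label{Sub:Scalars}
The next lemma is a form of Schur's lemma for theta groups. We include a proof that covers inseparable line bundles.

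\begin{Lem}\label{Lem:Scalars}
For $a\geq1$, the group $C$ acts on $H^1(B,L^a)$ by scalars. Hence $C^\circ$ acts trivially.
\end{Lem}
\begin{proof}
Put $M=L^a$ and $K=\ker\phi_M$. Let $m:B\times B\to B$ be the addition, and let $\mathcal N=m^*M\otimes\pr_2^*M^{-1}$. The change of variables $(x,y)\mapsto(x+y,y)$ and the K\"unneth formula give an equivariant isomorphism
\[ H^g(B\times B,\mathcal N)\simeq H^1(B,M)\otimes H^{g-1}(B,M^{-1}), \]
and the second factor is non-zero by Serre duality.

We also have $\mathcal N\simeq\pr_1^*M\otimes f^*\cP$, where $f(x,y)=(y,\phi_M(x))$. This isomorphism is equivariant, because both linearizations are trivial at the origin. The higher direct images of $\cP$ on $B^\vee$ vanish in degrees other than $g$, and in degree $g$ one gets the skyscraper sheaf $k$ at the origin, see \cite[\S13]{Mumford}. By flat base change along $\phi_M$, the sheaf $R^i\pr_{1*}\mathcal N$ vanishes for $i\neq g$ and is an $\cO_K$-module for $i=g$. The top direct image commutes with arbitrary base change, so restriction is an isomorphism
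\[ H^g(B\times B,\mathcal N)\xrightarrow{\sim}H^g(K\times B,\mathcal N)=H^0(K,M)\otimes H^g(B,\cO_B). \]
The last equality uses the equivariant trivialization of $\cP$ on $B\times0$.

Choose $N$ with $K\subset B[N]$. By Lemma \ref{Lem:Multiplier}, $\Gamma(N^2)$ acts trivially on $H^0(K,M)$. The group $\Gamma(p)$ acts trivially on $H^1(B,\cO_B)$, and so on its top exterior power $H^g(B,\cO_B)$. Thus $C$ acts trivially on $H^1(B,M)\otimes H^{g-1}(B,M^{-1})$. This is only possible if it acts by scalars on both factors.
\end{proof}

\section{Theta characters}\label{Sec:Theta}
In \S\ref{Sub:ThetaDef} we attach a character of $C^\circ$ to a cohomology class and a point of $B$. In \S\ref{Sub:Grids} we prove two interpolation lemmas. We use them in \S\ref{Sub:NonVanishing} to show that these characters have large image on any given open subgroup (Proposition \ref{Prop:NonVanishing}).

\subsection{Definition}\label{Sub:ThetaDef}
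A class $\xi\in H^1(B,L^a)$ defines an extension
\[ 0\to L^a\to\cF_\xi\to\cO_B\to0, \]
or equivalently the $L^a$-torsor $\cT_\xi$ of local sections lifting $1$. By \eqref{Eq:Vanishing}, the extension has no non-trivial automorphisms. It therefore has a unique equivariant structure for the stabilizer $\Gamma_\xi$ of $\xi$, which has finite index in $\Gamma$.

For $x\in B(k)$, let $T_{\xi,x}\subset\cF_{\xi,x}$ be the affine line of vectors lifting $1$. An element $\gamma\in\Ghat_\xi$ which fixes $x$ and acts trivially on $L_x$ acts on $T_{\xi,x}$ as translation by a vector $\theta_{\xi,x}(\gamma)\in L_x^a$. If $\gamma\in\Gamma_\xi$ and $s$ is a section of $\cT_\xi$ near $x$, then $\theta_{\xi,x}(\gamma)=(\gamma s-s)(x)$. Lemma \ref{Lem:Scalars} shows that $C^\circ\subset\Ghat_\xi$, so we get a continuous homomorphism
\[ \theta_{\xi,x}:C^\circ\to L_x^a. \]

\subsubsection{}
The $p$-th power map $L^a\to L^{ap}$ is additive and equivariant. Write $\Fr$ for the induced map on $H^1$. Pushing out gives a map $\cT_\xi\to\cT_{\Fr\xi}$, which is $\Gamma_\xi$-equivariant by uniqueness of the equivariant structure. Hence
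\begin{equation}\label{Eq:Frobenius}
\theta_{\Fr\xi,x}(\gamma)=\theta_{\xi,x}(\gamma)^p .
\end{equation}

\subsection{Sections on finite grids}\label{Sub:Grids}

\begin{Lem}\label{Lem:Hartogs}
Let $Y_0,\dots,Y_n$ be projective varieties over $k$, and let $\mathcal V$ be a vector bundle on $Y=\prod_iY_i$. There are very ample line bundles $H_i$ on $Y_i$ with the following property.

For each $i$, let $S_i\subset Y_i(k)$ be a finite set on which no non-zero section of $H_i$ vanishes identically. Put $S=\prod_iS_i$, and let $s\in\prod_{y\in S}\mathcal V_y$. Suppose that, for all $i$ and all $y\in S$, there is a section of $\mathcal V$ over the slice $\{y_0\}\times\dots\times Y_i\times\dots\times\{y_n\}$ which agrees with $s$ at the points of $S$ on that slice. Then $s$ extends to a global section of $\mathcal V$.
\end{Lem}
\begin{proof}
Choose very ample bundles $\cO_{Y_i}(1)$, and let $\cO(1)$ be their exterior product. Dualizing a presentation of $\mathcal V^*$ gives an exact sequence
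\[ 0\to\mathcal V\to\cO(m)^{\oplus b}\to\cO(m')^{\oplus b'} \]
with $m,m'\geq1$, in which the first map is injective on fibers. We take $H_i=\cO_{Y_i}(m')$.

Let $E_i=\prod_{y\in S_i}\cO_{Y_i}(m)_y$, and let $W_i\subset E_i$ be the image of $H^0(Y_i,\cO_{Y_i}(m))$. By assumption, each of the $b$ components of $s$ lies in
\[ \bigcap_i\,(E_0\otimes\dots\otimes W_i\otimes\dots\otimes E_n)=W_0\otimes\dots\otimes W_n. \]
So $s$ extends to a section $t$ of $\cO(m)^{\oplus b}$. The image of $t$ in $\cO(m')^{\oplus b'}$ vanishes on $S$. Restriction to $S$ is injective on $H^0(Y,\cO(m'))=\bigotimes_iH^0(Y_i,H_i)$, being a tensor product of injective maps. Hence $t$ is a section of $\mathcal V$.
\end{proof}

\begin{Lem}\label{Lem:Torsion}
Let $H$ be a very ample line bundle on an abelian variety $A$ of dimension $d\geq1$, and let $\ell\neq p$ be prime. Choose $h^0(A,H)$ points of $A[\ell]$ independently and uniformly. The probability that some non-zero section of $H$ vanishes at all of them is $O(\ell^{-2})$, where the constant depends only on $(A,H)$.
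\end{Lem}
\begin{proof}
Let $Z\in|H|$. The divisors in $|H|$ through the origin have no other base point. We can therefore choose $d-1$ of them, say $Z_1,\dots,Z_{d-1}$, whose intersection with $[\ell](Z)$ is finite. Then $Z\cap[\ell]^*Z_1\cap\dots\cap[\ell]^*Z_{d-1}$ is finite and contains $Z\cap A[\ell]$. As $[\ell]^*H$ is numerically equivalent to $H^{\ell^2}$, this intersection has at most $(H^d)\,\ell^{2d-2}$ points. A random point of $A[\ell]$ thus lies on $Z$ with probability at most $(H^d)\,\ell^{-2}$.

Now choose the points one at a time. While the space of sections vanishing at the chosen points is non-zero, the next point lowers its dimension except with probability at most $(H^d)\,\ell^{-2}$. The lemma follows.
\end{proof}

\subsection{Non-vanishing}\label{Sub:NonVanishing}
From here to the end of \S\ref{Sec:Free}, we assume that the datum has a frame $(A_i,G_i)_{0\leq i\leq n}$.

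\begin{Prop}\label{Prop:NonVanishing}
Let $\xi\in H^1(B,L)$ be non-zero, and let $U\subset C^\circ$ be an open subgroup. For every sufficiently large prime $\ell$, there is a point $x\in B[\ell]$ such that $\theta_{\xi,x}(U)$ contains a non-zero $\FF_p(\mu_\ell)$-subspace of $L_x$.
\end{Prop}
\begin{proof}
Choose $\Gamma'\subset\Gamma_\xi$ of finite index with $C^\circ\cap\Ghat'\subset U$, and put $C'=C\cap\Ghat'$. We write $\cF=\cF_\xi$ and $T_x=T_{\xi,x}$. In what follows $\ell$ is large, and in particular prime to $2p\deg\lambda\deg\pi$.

\smallskip
\emph{Step 1: general points.} For each $i$, fix a non-zero $X_i\in\operatorname{Lie}(G_i)\cap\End(B)$. Then $X_i^\dagger=-X_i$, so the pairing $\kappa_\ell(X_ix,\lambda y)$ on $B[\ell]$ is symmetric. It is non-trivial once $X_i\notin\ell\End(B)$. Hence
\[ q_i(x)=\kappa_\ell(X_ix,\lambda x)\in\mu_\ell \]
is a non-zero quadratic form on the $\FF_\ell$-vector space $B[\ell]$, written multiplicatively. Call $x\in B[\ell]$ \emph{general} if $q_i(x)\neq1$ for all $i$. The proportion of points that are not general is at most $2(n+1)/\ell$.

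By strong approximation \cite[Theorem 7.12]{PlatonovRapinchuk}, $G_i(\QQ)$ is dense in $G_i(\mathbb A_f)$. The arithmetic group $\Gamma_i\cap\Gamma'$ therefore has open closure in $G_i(\mathbb A_f)$. For large $\ell$, this closure contains the element that is $\exp(\ell X_i)$ at $\ell$ and $1$ at all other primes. Let $\sigma_i\in\Ghat'$ be a lift of this element, and choose $\gamma_i\in\Gamma_i\cap\Gamma'$ congruent to it modulo $\ell^2$. Both $\sigma_i$ and $\gamma_i$ are congruent to $1+\ell X_i$ modulo $\ell^2$. By Lemma \ref{Lem:Multiplier}, they fix every $x\in B[\ell]$ and act on $L_x$ by $q_i(x)$.

We claim that $C'$ acts non-trivially on $T_x$ for some general $x$. In the next three steps we assume the contrary and derive a contradiction.

\smallskip
\emph{Step 2: a point in each general fiber.} Let $K\subset\Ghat'$ be the normal subgroup of elements whose image in $(\End(B)\otimes\widehat\ZZ)^\times$ is trivial away from $\ell$ and congruent to $1$ modulo $\ell$. Then $K/C'$ is a pro-$\ell$ group. If $x$ is general, $K$ thus acts on the affine line $T_x$ through a finite $\ell$-group. It fixes the barycenter $s(x)$ of any orbit. This fixed point is unique, since $\sigma_0\in K$ has linear part $q_0(x)\neq1$. As $K$ is normal, $s(x)$ is fixed by the whole stabilizer of $x$ in $\Ghat'$. In particular it is fixed by every $\gamma_i$.

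\smallskip
\emph{Step 3: regularity along the frame.} Let $x$ be general. The element $\gamma_i$ acts trivially on the projective variety $x+A_i$. It acts on $L|_{x+A_i}$ by a constant, which must be $q_i(x)\neq1$. The eigenspace decomposition of $\cF|_{x+A_i}$ gives a $\gamma_i$-invariant section $s_{x,i}$ lifting $1$. If $y\in(x+A_i)\cap B[\ell]$ is general, then $s_{x,i}(y)=s(y)$, because $\gamma_i$ has only one fixed point on $T_y$.

\smallskip
\emph{Step 4: a global section.} Let $Y=\prod_iA_i$, and let $H_i$ be the line bundles given by Lemma \ref{Lem:Hartogs} for $\mathcal V=\pi^*\cF$. They do not depend on $\ell$. Let $S_i$ consist of $h^0(A_i,H_i)$ independent random points of $A_i[\ell]$. The grid $S=\prod_iS_i$ has a bounded number of points, and the image of each under $\pi$ is uniformly distributed in $B[\ell]$. By Step 1 and Lemma \ref{Lem:Torsion}, for large $\ell$ we can choose the $S_i$ so that all points of $\pi(S)$ are general and no non-zero section of $H_i$ vanishes on $S_i$.

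By Step 3 and Lemma \ref{Lem:Hartogs}, the vectors $s(\pi(y))$ for $y\in S$ extend to a section $t\in H^0(Y,\pi^*\cF)$. Its image in $H^0(Y,\cO_Y)=k$ is $1$. The two pullbacks of $t$ to $Y\times_BY\simeq Y\times\ker\pi$ differ by an element of $H^0(Y,\pi^*L)\otimes\cO(\ker\pi)$. This group vanishes because $\pi^*L$ has index one. By faithfully flat descent, $t$ comes from a splitting of $\cF$, contradicting $\xi\neq0$. This proves the claim.

\smallskip
\emph{Step 5: conclusion.} Choose a general $x$ and $c\in C'$ acting on $T_x$ as translation by $v\neq0$. Let $\zeta=q_0(x)$, a primitive $\ell$-th root of unity. Conjugation by $\sigma_0$ multiplies translations by $\zeta$. So $\sigma_0c\sigma_0^{-1}c^{-1}\in C^\circ\cap\Ghat'$ translates by $(\zeta-1)v\neq0$. Moreover $\sigma_0$ normalizes $C^\circ\cap\Ghat'$, so the group $\theta_{\xi,x}(C^\circ\cap\Ghat')$ is stable under multiplication by $\zeta$. It is the required subspace.
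\end{proof}

\section{The universal theta torsor}\label{Sec:Universal}
In \S\ref{Sub:Classification} we classify unipotent torsors built from the bundles $L^a$. In \S\ref{Sub:Equivariance} we make the universal one equivariant, and in \S\ref{Sub:Products} we compute the leading terms of the action of $C^\circ$ on its fibers.

\subsection{Classification of torsors}\label{Sub:Classification}
Fix $w\geq1$. By a \emph{weighted algebra} we mean a finite dimensional graded associative $k$-algebra $R=k\oplus R_1\oplus\dots\oplus R_w$. Morphisms preserve the grading, which we call the weight. Put $R_+=\bigoplus_{a\geq1}R_a$, and consider the Zariski sheaves of algebras and of groups
\[ \mathcal A_R=\bigoplus_{a\geq0}R_a\otimes L^a,\qquad \cU_R=1+\bigoplus_{a\geq1}R_a\otimes L^a\subset\mathcal A_R^\times. \]
Let $\Tors(R)$ be the set of isomorphism classes of right $\cU_R$-torsors on $B$.

Put $Z_a=H^1(B,L^a)^*$, placed in weight $a$, and $Z=\bigoplus_{a=1}^wZ_a$. Let $\Lambda$ be the tensor algebra of $Z$ modulo the elements of weight greater than $w$, and let $J=\Lambda_+$. Thus
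\[ \Hom(\Lambda,R)=\prod_a\Hom_k(Z_a,R_a). \]
Since $\Lambda/J^2=k\oplus Z$, we have $\Tors(\Lambda/J^2)=\bigoplus_aZ_a\otimes H^1(B,L^a)$. Let $\eta$ be the tautological element of this space.

\begin{Prop}\label{Prop:Universal}\hfill
\begin{enumerate}
\item For any weighted algebra $R$, a $\cU_R$-torsor has no non-trivial automorphisms.
\item There is a $\cU_\Lambda$-torsor $\cT$ lifting $\eta$.
\item For any such $\cT$ and any $R$, the map $\Hom(\Lambda,R)\to\Tors(R)$, $f\mapsto f_*\cT$, is a bijection.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $I\subset R_+$ be a graded ideal with $IR_+=R_+I=0$, and put $\mathcal I=\bigoplus_aI_a\otimes L^a$. We have a central extension
\[ 0\to\mathcal I\to\cU_R\to\cU_{R/I}\to1, \]
which is split as a sequence of sheaves of sets. If $R\neq k$, we can take for $I$ the non-zero part of highest weight, and so argue by induction on $\dim R$. An automorphism of a torsor which is trivial modulo $I$ is a global section of $\mathcal I$. Such a section vanishes by \eqref{Eq:Vanishing}, and this proves (1). The same induction shows that torsors are trivial on affine opens. We may thus work with \v{C}ech cocycles for a fixed affine cover.

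We claim that $\Tors(R)\to\Tors(R/I)$ is surjective, and that $H^1(B,\mathcal I)$ acts simply transitively on its fibers. The obstruction to lifting a cocycle lies in $H^2(B,\mathcal I)=0$. Two lifts of a given cocycle differ by a cocycle with values in $\mathcal I$. If the two lifts define isomorphic torsors, then the isomorphism is the identity modulo $I$ by (1), so their difference is a coboundary. This proves the claim. Applying it to the ideals $J^i/J^{i+1}\subset\Lambda/J^{i+1}$ gives (2).

Part (3) is clear for $R=k$. Otherwise let $I=R_a$ be the part of highest weight, and assume (3) for $R/I$. The map $\Hom(\Lambda,R)\to\Hom(\Lambda,R/I)$ is surjective, and
\[ \Hom_k(Z_a,R_a)=R_a\otimes H^1(B,L^a)=H^1(B,\mathcal I) \]
acts simply transitively on its fibers. Explicitly, $\delta$ sends $f$ to $f'=f+\delta\circ\pr_a$, where $\pr_a:\Lambda\to\Lambda/J^2\to Z_a$ is the projection. If $(u_{\alpha\beta})$ is a cocycle for $\cT$, then
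\[ f'(u_{\alpha\beta})=f(u_{\alpha\beta})\cdot\big(1+\delta(\pr_a u_{\alpha\beta})\big). \]
As $\cT$ lifts $\eta$, the class of $\delta(\pr_au_{\alpha\beta})$ in $H^1(B,\mathcal I)$ is $\delta$. The map in (3) is therefore equivariant for two simply transitive actions on corresponding fibers, and so it is bijective.
\end{proof}

\subsection{Equivariance}\label{Sub:Equivariance}
Fix $\cT$ as in Proposition \ref{Prop:Universal}. The linearization of $L$ gives an action of $\Gamma$ on $\Tors(R)$ by transport of structure, and this action is natural in $R$. For $\gamma\in\Gamma$ there is thus a unique endomorphism $f_\gamma$ of $\Lambda$ with $\gamma_*\cT\simeq f_{\gamma*}\cT$. Naturality gives $f_{\gamma\gamma'}=f_{\gamma'}f_\gamma$, so
\[ \rho:\Gamma\to\Aut(\Lambda),\qquad\rho(\gamma)=f_\gamma^{-1}, \]
is a homomorphism. We let $\Gamma$ act on $\mathcal A_\Lambda=\bigoplus_a\Lambda_a\otimes L^a$ diagonally, using $\rho$ on the first factor. By Proposition \ref{Prop:Universal}-(1), the isomorphisms $\rho(\gamma)_*\gamma_*\cT\simeq\cT$ are unique, and hence compatible with composition. They make $\cT$ an equivariant torsor under the equivariant group $\cU_\Lambda$.

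Reducing modulo $J^2$, we see that $\eta$ is invariant for the diagonal action. So $\rho$ acts on $J/J^2=Z$ by the dual of the natural action on $\bigoplus_aH^1(B,L^a)$. By Lemma \ref{Lem:Scalars}, the group $C^\circ$ acts trivially on $J/J^2$, and hence on every $J^i/J^{i+1}$.

\subsubsection{}\label{subsub:Fibers}
The vector bundle $\mathcal E=\cT\times^{\cU_\Lambda}\mathcal A_\Lambda$ is an equivariant right $\mathcal A_\Lambda$-module, locally free of rank one. Let $x\in B(k)$. Choose a basis of $L_x$, and use it to identify each $L_x^a$ with $k$ and the fiber of $\mathcal A_\Lambda$ with $\Lambda$. Let $e\in\mathcal E_x$ be the value of a local section of $\cT$. Then $\mathcal E_x=e\Lambda$. Since $C^\circ$ acts trivially on $L_x$, an element $\gamma\in C^\circ$ acts by
\begin{equation}\label{Eq:Action}
\gamma(ez)=e\,t(\gamma)\,\rho(\gamma)(z)\qquad\text{for all }z\in\Lambda,
\end{equation}
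where $t(\gamma)\in1+J$ is defined by $\gamma e=e\,t(\gamma)$. In particular, $C^\circ$ preserves the filtration by the subspaces $eJ^i$ and acts trivially on the graded pieces.

Let $\Theta(\gamma)\in Z$ be the class of $t(\gamma)-1$ modulo $J^2$. A class $\xi\in H^1(B,L^a)$ with $a\leq w$ is a linear form on $Z$, supported on $Z_a$. Pushing out $\cT$ along this form gives $\cT_\xi$, with its unique $\Gamma_\xi$-equivariant structure. Therefore
\begin{equation}\label{Eq:LeadingTerm}
\langle\Theta(\gamma),\xi\rangle=\theta_{\xi,x}(\gamma)\qquad\text{for }\gamma\in C^\circ.
\end{equation}

\subsection{Independence of products}\label{Sub:Products}
A \emph{filtered unipotent representation} of a profinite group $\Delta$ is a finite dimensional $k$-vector space $E$ with a continuous action of $\Delta$ and a finite filtration $E=E^0\supset E^1\supset\dots\supset0$, such that $(\delta-1)E^i\subset E^{i+1}$ for all $\delta\in\Delta$. The action factors through a finite $p$-group.

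\begin{Prop}\label{Prop:Products}
Let $c\geq1$, and let $U\subset C^\circ$ be an open subgroup. There are a filtered unipotent representation $E$ of $C^\circ$, a vector $e\in E$, and elements $u_1,\dots,u_c\in U$, such that the vectors
\[ (u_{\sigma(1)}-1)\cdots(u_{\sigma(c)}-1)e,\qquad\sigma\in\mathfrak S_c, \]
are linearly independent in $E^c/E^{c+1}$.
\end{Prop}
\begin{proof}
Take $w=cp^{c-1}$. The homomorphism $\rho$ has finite image and does not depend on a point of $B$. After shrinking $U$ we may thus assume $\rho(U)=1$. Fix a non-zero $\xi\in H^1(B,L)$. The degree of $\FF_p(\mu_\ell)$ over $\FF_p$ tends to infinity with $\ell$. So Proposition \ref{Prop:NonVanishing} gives a point $x$ and elements $u_1,\dots,u_c\in U$ such that the values $v_i=\theta_{\xi,x}(u_i)$ are linearly independent over $\FF_p$. We take $E=\mathcal E_x$ and $E^i=eJ^i$, with notation as in \S\ref{subsub:Fibers}.

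By \eqref{Eq:Frobenius} and \eqref{Eq:LeadingTerm},
\[ \langle\Theta(u_i),\Fr^{j}\xi\rangle=v_i^{p^{j}}\qquad\text{for }0\leq j<c. \]
The Moore matrix $(v_i^{p^j})$ is invertible. Otherwise, a non-zero additive polynomial of degree at most $p^{c-1}$ would vanish on the $p^c$ elements in the $\FF_p$-span of the $v_i$. It follows that the projections $z_i$ of $\Theta(u_i)$ to $Z'=\bigoplus_{a\leq p^{c-1}}Z_a$ are linearly independent over $k$.

Since $\rho(u_i)=1$, formula \eqref{Eq:Action} gives
\[ (u_{\sigma(1)}-1)\cdots(u_{\sigma(c)}-1)e\equiv e\,\Theta(u_{\sigma(1)})\cdots\Theta(u_{\sigma(c)})\pmod{E^{c+1}}. \]
All tensors in $(Z')^{\otimes c}$ have weight at most $w$. The projection $Z^{\otimes c}\to(Z')^{\otimes c}$ therefore factors through $J^c/J^{c+1}$. It sends the products above to the tensors $z_{\sigma(1)}\otimes\dots\otimes z_{\sigma(c)}$, which are linearly independent.
\end{proof}

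\section{Free subgroups}\label{Sec:Free}
We now deduce Theorem \ref{Thm:General} from Proposition \ref{Prop:Products}. In \S\ref{Sub:OneRelation} we show that each homogeneous relation holds only on a set of measure zero, and in \S\ref{Sub:ProofGeneral} we apply the Magnus expansion.

\subsection{A single relation}\label{Sub:OneRelation}
Let $E$ be a filtered unipotent representation of $C^\circ$. For $\gamma\in C^\circ$, let $\partial(\gamma)$ be the endomorphism of degree one of $\operatorname{gr}E$ induced by $\gamma-1$. The identity $\gamma\gamma'-1=(\gamma-1)+(\gamma'-1)+(\gamma-1)(\gamma'-1)$ shows that
\begin{equation}\label{Eq:Additive}
\partial(\gamma\gamma')=\partial(\gamma)+\partial(\gamma').
\end{equation}
Let $f\in\FF_p\langle Y_1,\dots,Y_r\rangle$ be a non-zero non-commutative polynomial, homogeneous of degree $c\geq1$. For $\boldsymbol\gamma\in(C^\circ)^r$ we write $f(\partial\boldsymbol\gamma)=f(\partial(\gamma_1),\dots,\partial(\gamma_r))$. Let $\mathcal Z_f\subset(C^\circ)^r$ be the closed set of tuples such that $f(\partial\boldsymbol\gamma)=0$ on $\operatorname{gr}E$ for every $E$.

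\begin{Lem}\label{Lem:Null}
The set $\mathcal Z_f$ has Haar measure zero.
\end{Lem}
\begin{proof}
Let $Y_{i_1}\cdots Y_{i_c}$ be a monomial occurring in $f$. Let $U\subset C^\circ$ be an open normal subgroup, and choose $E$ and $u_1,\dots,u_c\in U$ as in Proposition \ref{Prop:Products}. For $I\subset\{1,\dots,c\}$, let $\mathbf u_I\in U^r$ be the tuple whose $i$-th entry is the product, in any order, of the $u_j$ with $j\in I$ and $i_j=i$.

Fix $\boldsymbol\gamma\in(C^\circ)^r$. The substitution $Y_i=\partial(\gamma_i)+\sum_{j:\,i_j=i}t_j\partial(u_j)$ turns $f$ into a polynomial of degree at most $c$ in commuting variables $t_1,\dots,t_c$. By \eqref{Eq:Additive}, its value at the indicator vector of $I$ is $f(\partial(\boldsymbol\gamma\mathbf u_I))$. The alternating sum of these values is the coefficient of $t_1\cdots t_c$, so
\[ \sum_I(-1)^{c-|I|}f(\partial(\boldsymbol\gamma\mathbf u_I))=\sum_{\sigma\in\mathfrak S_c}a_\sigma\,\partial(u_{\sigma(1)})\cdots\partial(u_{\sigma(c)}). \]
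Here $a_\sigma$ is the coefficient of $Y_{i_{\sigma(1)}}\cdots Y_{i_{\sigma(c)}}$ in $f$. As $a_{\mathrm{id}}\neq0$, the right hand side is non-zero by Proposition \ref{Prop:Products}. Hence for every $\boldsymbol\gamma$ there is an $I$ with $\boldsymbol\gamma\mathbf u_I\notin\mathcal Z_f$.

The $2^c$ elements $\mathbf u_I$ do not depend on $\boldsymbol\gamma$. So in each coset of $U^r$, the complement of $\mathcal Z_f$ has relative measure at least $2^{-c}$. Writing $\mu$ for the Haar measure, we get
\[ \mu(\mathcal Z_f)\leq(1-2^{-c})\,\mu(\mathcal Z_f\cdot U^r). \]
Because $\mathcal Z_f$ is closed, $\mu(\mathcal Z_f\cdot U^r)$ tends to $\mu(\mathcal Z_f)$ as $U$ shrinks. Thus $\mu(\mathcal Z_f)=0$.
\end{proof}

\subsection{Random elements are free}\label{Sub:ProofGeneral}
Let $\Phi_r(p)$ be the free pro-$p$ group on $y_1,\dots,y_r$. The assignment $y_i\mapsto1+Y_i$ identifies its completed group algebra over $\FF_p$ with the ring $\FF_p\langle\!\langle Y_1,\dots,Y_r\rangle\!\rangle$ of non-commutative power series, see \cite[I.1.5]{SerreGC}.

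\begin{proof}[Proof of Theorem \ref{Thm:General}]
There are countably many $f$. By Lemma \ref{Lem:Null}, almost every $\boldsymbol\gamma$ lies in none of the sets $\mathcal Z_f$. Fix such a tuple, and let $\varphi$ be the homomorphism from $\Phi_r(p)$ to the maximal pro-$p$ quotient of $C^\circ$ which sends $y_i$ to the image of $\gamma_i$.

Let $y\in\Phi_r(p)$ be non-trivial. Its expansion has the form $1+f+(\text{terms of higher degree})$, where $f\neq0$ is homogeneous of some degree $c\geq1$. Choose a filtered unipotent representation $E$ with $f(\partial\boldsymbol\gamma)\neq0$. The operator $\varphi(y)-1$ sends $E^i$ to $E^{i+c}$, and the induced endomorphism of $\operatorname{gr}E$ is $f(\partial\boldsymbol\gamma)$. So $\varphi(y)\neq1$, and $\varphi$ is injective.
\end{proof}

\section{Complex and quaternionic hyperbolic lattices}\label{Sec:Lattices}
We return to the notation $F,D,V,h,G,\Gamma$ of \S\ref{Sub:IntroMain}, and put $d=[F:\QQ]$. In \S\ref{Sub:Construction} we attach a framed index one datum to each $p\in\Sigma(D)$. In \S\ref{Sub:Proofs} we prove Theorems \ref{Thm:Free} and \ref{Thm:Nilpotent}.

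\subsection{Constructing the datum}\label{Sub:Construction}

\begin{Lem}\label{Lem:AbelianVariety}
Let $p\in\Sigma(D)$. There is a polarized abelian variety $A/k$ of dimension $d$ with an embedding $D\subset\End^0(A)$, such that the Rosati involution induces the standard involution of $D$. In the quaternionic case, $A$ can be chosen supersingular.
\end{Lem}
\begin{proof}
In the quaternionic case, let $E_0/k$ be a supersingular elliptic curve, so that $\End^0(E_0)=D_{p,\infty}$. Take $A=E_0\otimes_\ZZ\cO_F$, polarized by the positive definite trace form of $\cO_F$. Then $\End^0(A)=D_{p,\infty}\otimes\End_\QQ(F)$. The Rosati involution is conjugation on the first factor and the adjoint for the trace form on the second. It induces the standard involution on $D=D_{p,\infty}\otimes F$.

In the complex case, choose an abelian variety over a number field with complex multiplication by $D$, and a polarization inducing complex conjugation. It has potentially good reduction everywhere by \cite[Theorem 6]{SerreTate}. We take its reduction at a place above $p$.
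\end{proof}

\begin{Prop}\label{Prop:Datum}
Let $p\in\Sigma(D)$. Then $\Gamma$ is part of a framed index one datum $(B,\lambda,\Gamma)$ with $B$ isogenous to $A^{n+1}$. The group $C$ of this datum is the congruence kernel of $\Gamma$.
\end{Prop}
\begin{proof}
We regard $V$ as the right $D$-space of column vectors. After a change of basis, $h$ is given by a diagonal matrix $\operatorname{diag}(a_0,\dots,a_n)$ with $a_j\in F^\times$, which we also denote by $h$. Exactly one of the $(n+1)d$ real numbers $\iota(a_j)$, for $\iota:F\to\RR$, is negative. We have $\Gamma\subset M_{n+1}(D)\subset\End^0(A^{n+1})$.

The arithmetic group $\Gamma$ is finitely generated and preserves a lattice in $V$. Its $\ZZ$-span in $M_{n+1}(D)$ therefore has a finite basis $b_1,\dots,b_m$. Choose $N\geq1$ such that all $Nb_j$ are endomorphisms of $A^{n+1}$, and let $B$ be the image of
\[ (Nb_1,\dots,Nb_m):A^{n+1}\to(A^{n+1})^m. \]
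The map $A^{n+1}\to B$ is an isogeny, because $1$ lies in the span of the $b_j$. We use it to identify the endomorphism algebras. For $\gamma\in\Gamma$, each $b_j\gamma$ is an integral combination of $b_1,\dots,b_m$. The resulting integral matrix preserves $B$ and induces $\gamma$. So $\Gamma\subset\End(B)^\times$.

Let $\lambda_0$ be a polarization of $B$ corresponding to a positive multiple of the product polarization. Its Rosati involution induces the conjugate transpose on $M_{n+1}(D)$. Multiply $h$ by a positive integer so that $h\in\End(B)$, and put $\lambda=\lambda_0h$. This is a symmetric isogeny, and $u^\dagger=h^{-1}\,{}^t\bar u\,h$ for $u\in M_{n+1}(D)$. Hence $G\subset\mathbf U(B,\lambda)$. The groups $\Gamma(N)$ are the principal congruence subgroups for the faithful representation of $G$ on $\End^0(B)$, so $C$ is the congruence kernel.

To compute the index of $L$, take the ample bundle $H=(1,\lambda_0)^*\cP$. An element $a\in F$ has degree $N_{F/\QQ}(a)^2$ on $A$, and so
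\[ \chi(H^t\otimes L)^2=\deg\big(2\lambda_0(t+h)\big)=\deg(2\lambda_0)\prod_{j,\iota}\big(t+\iota(a_j)\big)^2. \]
Thus $\chi(H^t\otimes L)$ has exactly one positive root, and $L$ has index one.

It remains to find a frame. The vectors on which $h$ is totally positive form a non-empty open subset of $V\otimes_\QQ\RR$. So $V$ has a $D$-basis $v_0,\dots,v_n$ of such vectors. Each $v_i$ defines an element of $\Hom(A,B)\otimes\QQ$, and we let $A_i\subset B$ be its image. Since the $v_i$ form a basis, $\prod_iA_i\to B$ is an isogeny. Let $G_i=\Res_{F/\QQ}\SU(v_i^\perp)\subset G$. Then $G_i(\RR)$ is the product of a compact group with $\SU(n-1,1)$ or $\Sp(n-1,1)$. As $n\geq2$, the group $G_i$ is simply connected and almost $\QQ$-simple, and $G_i(\RR)$ is not compact. Finally, the arithmetic group $\Gamma_i=\Gamma\cap G_i(\QQ)$ fixes $v_i$, so it acts trivially on $A_i$.
\end{proof}

\subsection{Proofs of the main theorems}\label{Sub:Proofs}

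\begin{proof}[Proof of Theorem \ref{Thm:Free}]
The first assertion follows from Proposition \ref{Prop:Datum} and Theorem \ref{Thm:General}. Taking $r=2$, we obtain a closed subgroup $\Delta\subset C^\circ$ with a surjection onto $\Phi_2(p)$. A Sylow pro-$p$ subgroup of $\Delta$ still surjects, and lifting the two generators to it splits the surjection. So $C$ contains $\Phi_2(p)$. The closed commutator subgroup of $\Phi_2(p)$ is a free pro-$p$ group of countably infinite rank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Nilpotent}]
Suppose that $P$ is generated by $r$ elements. The group $C^\circ$ does not depend on $p$, so one tuple satisfies the conclusion of Theorem \ref{Thm:Free} for all $p$ dividing $|P|$. The closed subgroup $\Delta$ that it generates maps onto each Sylow subgroup of $P$. Since these have coprime orders, we get a surjection $\psi:\Delta\to P$ onto their product.

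Let $\Gamma_{\mathrm{tf}}\subset\Gamma$ be a torsion-free principal congruence subgroup. Its closure $\Ghat_{\mathrm{tf}}$ contains $C$. Choose an open normal subgroup $U$ of $\Ghat$, contained in $\Ghat_{\mathrm{tf}}$, with $U\cap\Delta\subset\ker\psi$. Then $\psi$ extends to a homomorphism $\Delta U\to P$ which is trivial on $U$. The group $\Gamma_1=\Gamma\cap\Delta U$ is torsion-free of finite index. For every $N$, the group $\Gamma_1\cap\Gamma(N)$ is dense in an open subgroup of $\Delta U$ containing $\Delta$, so it maps onto $P$. This proves (1).

For (2), let $m$ be the product of the primes dividing $2|P|$. Take $F=\QQ(\sqrt m)$ and $h=\operatorname{diag}(1,\dots,1,\sqrt m)$. In the complex case take $D=F(\sqrt{-1})$. In the quaternionic case let $D$ be ramified exactly at the two real places. Every prime dividing $|P|$ ramifies in $F$, so it has local degree two and lies in $\Sigma(D)$. The form $h$ is definite at one real place, hence anisotropic, and so $\Gamma$ is cocompact. Choose $\Gamma_1\to P$ as in (1), with kernel $\Gamma_2$. The group $\Gamma_1$ acts freely on the symmetric space $\mathbf H$ of $G(\RR)$, so $P$ acts freely on the closed manifold $\Gamma_2\backslash\mathbf H$.
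\end{proof}

\section{The theta measure}\label{Sec:Measure}
We assume that we are in the quaternionic case, and let $(B,\lambda,\Gamma)$ be the datum of Proposition \ref{Prop:Datum}, with $B$ supersingular. We construct the theta measure in \S\ref{Sub:MeasureConstruction} and prove Theorem \ref{Thm:Measure} in \S\ref{Sub:MeasureProof}.

\subsection{Construction}\label{Sub:MeasureConstruction}
Use Proposition \ref{Prop:NonVanishing} to choose $\xi\in H^1(B,L)$, a prime $\ell\neq p$ and a point $x\in B[\ell]$ such that $\theta_{\xi,x}$ is non-zero on $C^\circ$. Put $\Gamma'=\Gamma_\xi\cap\Gamma(\ell^2)$ and
\[ M_j=H^0(x+B[p^j],L),\qquad M=\varprojlim_jM_j. \]
By Lemma \ref{Lem:Multiplier}, $\Gamma'\cap\Gamma(p^{2j})$ acts trivially on the restriction of $L$ to $x+B[p^j]$. If $s$ is a section of $\cT_\xi$ near $x$, we therefore get a homomorphism
\[ \theta_j:\Gamma'\cap\Gamma(p^{2j})\to M_j,\qquad\gamma\mapsto(\gamma s-s)|_{x+B[p^j]}. \]
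These homomorphisms are independent of $s$ and compatible as $j$ varies.

Since $B[p^\infty]$ is connected, $M$ is the completion of $L$ at $x$. A generator identifies it with $\cO(B[p^\infty])=k[\![t_1,\dots,t_g]\!]$. The integral Fourier transform \cite[\S7]{GvHH} then identifies the continuous dual $\varinjlim_jM_j^*$ with $\cO(T_pB^\vee)$. The \emph{theta measure} is the map
\[ \cO(T_pB^\vee)=\varinjlim_jM_j^*\to\widetilde H^1(\Gamma',k),\qquad M_j^*\ni\varphi\mapsto\varphi\circ\theta_j. \]

\subsection{The image is infinite dimensional}\label{Sub:MeasureProof}

\begin{Lem}\label{Lem:NoInvariants}
A non-trivial element $\gamma\in\Gamma'\cap\Gamma(p^2)$ fixes no non-zero $f\in M$.
\end{Lem}
\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $k[\![t_1,\dots,t_g]\!]$, and let $I_j$ be the ideal of $B[p^j]$. On a power of a supersingular elliptic curve, the kernel of $p^j$ is the kernel of the $2j$-th iterate of Frobenius. As $B$ is isogenous to such a power, $B[p^j]$ lies between the kernels of two iterates of Frobenius whose orders differ from $2j$ by a bounded amount. So there is a constant $b$ such that
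\begin{equation}\label{Eq:Ideals}
\mathfrak m^{p^{2j+b}}\subset I_j\subset\mathfrak m^{p^{2j-b}}\qquad\text{for all large }j.
\end{equation}

Write $\gamma=1+p^iX$ with $i\geq2$ and $X\notin p\End(B)$. For $j\geq i$ we have $\gamma^{p^{j-i}}=1+p^jX_j$, where $X_j\equiv X \bmod p$ and $X_j\in\ell^2\End(B)$. Apply Lemma \ref{Lem:Multiplier} with $N=\ell p^j$, together with \eqref{Eq:Compatibility}. It shows that $\gamma^{p^{j-i}}$ acts on $M_j$ as multiplication by the function
\[ q(y)=\kappa_{p^j}(X_jy,\lambda y),\qquad y\in B[p^j]. \]
If $\gamma$ fixes $f$, then $(q-1)f=0$ modulo $I_j$.

The relation $\gamma^\vee\lambda\gamma=\lambda$ gives $X_j^\vee\lambda\equiv-\lambda X_j \bmod p^j$. For $r\leq j$ and scheme-valued points $y,y'$ of $B[p^r]$, it follows that
\[ \frac{q(y+y')}{q(y)q(y')}=\kappa_{p^j}(2X_jy,\lambda y')=\kappa_{p^r}(y',2p^{j-r}\lambda X_jy)^{-1}. \]
If $q=1$ on $B[p^r]$, then $2p^{j-r}\lambda X_j$ kills $B[p^r]$, since $\kappa_{p^r}$ is perfect. In that case $2\deg(\lambda)\,p^{j-r}X_j\in p^r\End(B)$, which forces $2r\leq j+v$ for $v=v_p(2\deg\lambda)$.

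Take $j$ large and $r=\lfloor(j+v)/2\rfloor+1$. Then a power series lifting $q-1$ does not lie in $I_r$. By \eqref{Eq:Ideals}, its order of vanishing is less than $p^{j+v+2+b}$. Its product with $f$ lies in $I_j$, and so has order at least $p^{2j-b}$. Letting $j$ tend to infinity gives $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Measure}]
The group $C^\circ$ lies in the closure of $\Gamma'\cap\Gamma(p^j)$ for every $j$. So the $\theta_j$ induce a homomorphism $\theta:C^\circ\to M$, which is equivariant for conjugation by $\Gamma'$. Let $W\subset M$ be the $k$-span of its image. This is a $\Gamma'$-stable subspace. It is non-zero, because the value of $\theta(\gamma)$ at $x$ is $\theta_{\xi,x}(\gamma)$.

If $W$ were finite dimensional, it would inject into some $M_j$ with $j\geq1$. The infinite group $\Gamma'\cap\Gamma(p^{2j})$ would then act trivially on $W$, contrary to Lemma \ref{Lem:NoInvariants}. So $W$ is infinite dimensional.

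Finally, suppose that $\varphi\circ\theta_j$ vanishes in $\widetilde H^1(\Gamma',k)$. Then it vanishes on $C^\circ$, so $\varphi$ annihilates $W$. Continuous linear forms separate the points of $M$, so the annihilator of $W$ has infinite codimension in $\varinjlim_jM_j^*$. The same is therefore true of the kernel of the theta measure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abert} M. Ab\'ert, \emph{Group laws and free subgroups in topological groups}, Bull. London Math. Soc. \textbf{37} (2005), 525--534.

\bibitem{BelolipetskyLubotzky} M. Belolipetsky and A. Lubotzky, \emph{Finite groups and hyperbolic manifolds}, Invent. Math. \textbf{162} (2005), 459--472.

\bibitem{EmeryKim} V. Emery and I. Kim, \emph{Quaternionic hyperbolic lattices of minimal covolume}, Forum Math. Sigma \textbf{10} (2022).

\bibitem{GvHH} A. Graham, P. van Hoften and S. Howe, \emph{$p$-adic Fourier theory in families}, arXiv:2507.05374.

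\bibitem{Kazhdan} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{KingsSprang} G. Kings and J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, arXiv:1912.03657.

\bibitem{Laudal} O. A. Laudal, \emph{Noncommutative deformations of modules}, Homology Homotopy Appl. \textbf{4} (2002), 357--396.

\bibitem{LinearProfinite} \emph{Linear representations and profinite completions, II}, preprint, arXiv:2612.34979.

\bibitem{Lubotzky82} A. Lubotzky, \emph{Free quotients and the congruence kernel of $\mathrm{SL}_2$}, J. Algebra \textbf{77} (1982), 411--418.

\bibitem{Lubotzky96} A. Lubotzky, \emph{Free quotients and the first Betti number of some hyperbolic manifolds}, Transform. Groups \textbf{1} (1996), 71--82.

\bibitem{LubotzkyStover} A. Lubotzky and M. Stover, \emph{Finite groups and complex projective surfaces}, arXiv:2512.19505.

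\bibitem{Melnikov} O. V. Mel'nikov, \emph{The congruence kernel of the group $\mathrm{SL}_2(\mathbb{Z})$}, Dokl. Akad. Nauk SSSR \textbf{228} (1976), 1034--1036.

\bibitem{Mumford} D. Mumford, \emph{Abelian varieties}, second edition, Oxford University Press, 1974.

\bibitem{PlatonovRapinchuk} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Polishchuk} A. Polishchuk, \emph{Indefinite theta series of signature $(1,1)$ from the point of view of homological mirror symmetry}, arXiv:math/0003076.

\bibitem{PrasadRapinchuk} G. Prasad and A. S. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

\bibitem{Serre} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$}, Ann. of Math. \textbf{92} (1970), 489--527.

\bibitem{SerreGC} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

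\bibitem{SerreTate} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968), 492--517.

\end{thebibliography}

\end{document}
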